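\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FX}{\mathfrak{X}}
\newcommand{\gr}{\mathrm{gr}}
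\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pt}{\mathsf{pt}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\tF}{\widetilde F}
\newcommand{\tA}{\widetilde A}
\newcommand{\tS}{\widetilde S}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\bg}{{\boldsymbol\gamma}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\PE}{PE}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Chern filtration for stacks of one-dimensional sheaves]{On the Chern filtration for the moduli stacks\\ of one-dimensional sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Chern filtration on the cohomology of the stack of semistable one-dimensional sheaves on a del Pezzo surface, for every curve class, Euler characteristic and polarization. It equals the perverse filtration induced by BPS integrality, and it restricts to the usual perverse filtration on the intersection cohomology of the singular moduli space. This establishes a stacky $P=C$ identity, as proposed by Kononov, Lim, Moreira and Pi. We also show that the Chern filtration degenerates the cohomological Hall algebra to a free shuffle algebra, and we describe the associated graded ideal of tautological relations.
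\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $S$ be a complex del Pezzo surface and fix $A\in\Pic(S)_\BQ$. We call a pure one-dimensional sheaf $F$ on $S$ \emph{$A$-semistable} if
\[
\chi(F)=A\cdot c_1(F),\qquad \chi(F')\le A\cdot c_1(F')\ \text{ for all }F'\subset F.
\]
For $A=\mu H$ these are the $H$-semistable sheaves of slope $\mu$. Let $\Lambda$ be the set of nonzero effective classes $\beta$ with $A\cdot\beta\in\BZ$. For $\beta\in\Lambda$, the $A$-semistable sheaves of class $\beta$ form a smooth stack $\FM_\beta=\FM^A_\beta$. It comes with a projective good moduli space and a support map,
\[
\FM_\beta\xrightarrow{\ \pi\ }M_\beta\xrightarrow{\ h\ }|\beta|.
\]
The perverse filtration of $h$ on the intersection cohomology of $M_\beta$ defines the refined Gopakumar--Vafa invariants of the local surface.

In the coprime case $M_\beta$ is smooth, and the $P=C$ conjecture \cite{KPS,KLMP} identifies the perverse filtration with the Chern filtration defined by tautological classes. This was recently proved by Zhao \cite{Zhao}. In general $M_\beta$ is singular, has no universal sheaf, and its intersection cohomology has no cup product, so tautological classes must be taken on the stack. Kononov, Lim, Moreira and Pi proposed a \emph{stacky} $P=C$ conjecture on the basis of computations for $\BP^2$ in low degrees. They singled out the interaction between the Chern filtration and BPS integrality as the missing ingredient \cite[Section 0.5(iii)]{KLMP}.

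In this paper we determine that interaction. All cohomology groups have rational coefficients. We write $w(\beta)=-K_S\cdot\beta$ and $2g(\beta)-2=\beta^2-w(\beta)$.

\subsection{Tautological classes and two filtrations}
Put $\CH_\beta=H^*(\FM_\beta)$. The universal sheaf $\CF$ gives classes
\[
\ch_k(\xi)=\int_S\ch_k(\CF)\cdot\xi\in\CH_\beta,\qquad k\ge1,\quad \xi\in H^*(S),
\]
and we assign to $\ch_k(\xi)$ the \emph{Chern degree} $k-1$. The \emph{Chern filtration} has as its $k$-th step $C_k\CH_\beta$ the span of the monomials of Chern degree at most $k$. The same definition applies to any family of sheaves, and $\gr$ will always refer to this filtration. Two classes play a special role:
\[
\eta=\ch_1(\pt)\in C_0\CH^2_\beta,\qquad u=\ch_2(-K_S)/w(\beta)\in C_1\CH^2_\beta .
\]
The first is the pullback of the hyperplane class of $|\beta|$.

Let $\IC_\beta$ be the intersection complex of the closure of the stable locus in $M_\beta$, and let $\IH_\beta=H^*(\IC_\beta[-\beta^2-1])$. For ample $\beta$ this is $\IH^*(M_\beta)$. It is canonically a subspace of $\CH_\beta$, see Theorem \ref{thm:int}. With $b=\dim|\beta|$, the subspace $P_k\IH_\beta$ is the image of the cohomology of ${}^p\tau_{\le b+k}\big(Rh_*\IC_\beta[-\beta^2-1]\big)$.

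The stack of short exact sequences defines the Hall product
$*\colon\CH_\gamma\otimes\CH_{\gamma'}\to\CH_{\gamma+\gamma'}$, of cohomological degree $2\gamma\cdot\gamma'$. BPS integrality builds $\CH=\BQ\oplus\bigoplus_{\beta\in\Lambda}\CH_\beta$ from the spaces $\IH_\beta[u]$ by means of this product. It carries the perverse filtration to the stack as follows.

\begin{defn}
The subspace $P_k\CH_\beta$ is spanned by the products $(u^{n_1}x_1)*\dots*(u^{n_s}x_s)$, where $x_i\in P_{k_i}\IH_{\gamma_i}$, $\sum\gamma_i=\beta$, and
$\sum_i(n_i+k_i)+\sum_{i<j}\gamma_i\cdot\gamma_j\le k$.
\end{defn}

\subsection{Main results}

\begin{thm}\label{thm:main}
For every del Pezzo surface $S$, every $A$ and every $\beta\in\Lambda$, we have
\[
P_\bullet H^*(\FM_\beta)=C_\bullet H^*(\FM_\beta)\qquad\text{and}\qquad P_\bullet\IH_\beta=\IH_\beta\cap C_\bullet H^*(\FM_\beta).
\]
\end{thm}

In particular, the perverse filtration of the stack is multiplicative for the cup product. The second result computes the refined Poincar\'e series
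\[
\Omega(\FM_\beta)=\sum_{i,j}\dim\gr_iH^{i+j}(\FM_\beta)\,q^it^j
\]
in terms of the refined Gopakumar--Vafa polynomials $\Omega^P_\beta=\sum\dim\gr^P_i\IH_\beta^{i+j}\,q^it^j$. For a sum of monomials $\mathbf m$ in $\sqrt q,\sqrt t,e^\beta$ we put $\PE(\sum c_{\mathbf m}\mathbf m)=\prod(1-\mathbf m)^{-c_{\mathbf m}}$.

\begin{thm}\label{thm:formula}
We have
\begin{equation}\label{eq:PE}
1+\sum_{\beta\in\Lambda}(-\sqrt{qt})^{-\beta^2}\,\Omega(\FM_\beta)\,e^\beta
=\PE\Big(\sum_{\beta\in\Lambda}(-\sqrt{qt})^{-\beta^2}\,\frac{\Omega^P_\beta}{1-qt}\,e^\beta\Big).
\end{equation}
\end{thm}

Both theorems come from a description of $\gr\,\CH$. Let $\BD$ be the polynomial ring on the symbols $\ch_k(\xi)$, graded by Chern degree. Let $\FX_\beta\to X_\beta$ be the moduli stack and space of stable sheaves of class $\beta$ with $\chi=1$, and put $G_\beta=\gr\,H^*(X_\beta)$. A \emph{decomposition} of $\beta$ is a tuple $\bb=(\beta_1,\dots,\beta_s)$ in $\Lambda$ with sum $\beta$. The direct sum of the universal sheaves on $\prod\FX_{\beta_i}$ gives a homomorphism
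\begin{equation}\label{eq:symbol}
\BD\longrightarrow G_\bb\coloneqq G_{\beta_1}[u_1]\otimes\dots\otimes G_{\beta_s}[u_s].
\end{equation}

\begin{thm}\label{thm:structure}\leavevmode
\begin{enumerate}
\item[(i)] The kernel of $\BD\twoheadrightarrow\gr\,\CH_\beta$ is the intersection of the kernels of the maps \eqref{eq:symbol} over all decompositions of $\beta$.
\item[(ii)] We have $C_i\CH_\gamma*C_j\CH_{\gamma'}\subset C_{i+j+\gamma\cdot\gamma'}\CH_{\gamma+\gamma'}$. The algebra $(\gr\,\CH,*)$ is generated by the spaces $(\gr\,\IH_\gamma)[u]$, subject only to the relations $x*x'=(-1)^{\gamma\cdot\gamma'}x'*x$.
\item[(iii)] The map $\gr\,\CH_\beta\to G_\beta[u]$ given by (i) restricts to an isomorphism $\gr^P\IH_\beta\simeq G_\beta$.
\end{enumerate}
\end{thm}

For $\BP^2$, part (i) shows that the ring $\gr\,H^*(\FM_{d,\chi})$ depends only on $d$ and $\gcd(d,\chi)$. Part (iii) gives the perverse graded intersection cohomology a canonical ring structure, generated by tautological classes and independent of $A$. The product in (ii) is given by the shuffle formula \eqref{eq:shuffle}. We also compute $\Omega$ for the intermediate stacks that appear when $A$ is perturbed (Corollary \ref{cor:intermediate}).

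\subsection{Relation to earlier work}
The Chern filtration on stacks of bundles on a curve was studied by Lim, Moreira and Pi \cite{LMP}. In rank two they found that a Harder--Narasimhan stratum of codimension $c$ first contributes in Chern degree $2c$. So the shift by $\gamma\cdot\gamma'$ in Theorem \ref{thm:structure}(ii) is not a formal property of Hall products. We borrow their strategy: modify Mumford classes to lower their Chern degree, then show by counting that the bounds are sharp. Their conjectures on bundles of higher rank are not addressed here.

We use the coprime $P=C$ theorem from the preprint \cite{Zhao}, for $\chi=1$ only. Earlier results in a range of degrees are in \cite{MSY,PSSZ}. We also use BPS integrality and the $\chi$-independence of Betti numbers; all three inputs are stated in Section \ref{sec:prelim}. Hall algebras and $\chi$-independence for symplectic surfaces are treated in \cite{DHKSV}.

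The proof has three steps. Section \ref{sec:top} constructs maps $\gr\,\CH_\beta\to G_\bb$ by showing that integrals in top Chern degree survive wall-crossing, even for non-coprime classes. For coprime classes this was anticipated in \cite{LMP}, whose authors have also announced an approach through parabolic sheaves (see \cite[Section 1.3]{Zhao}). The use of auxiliary flags follows Mochizuki and Joyce \cite{Moc,Joy}. Section \ref{sec:series} shows that these maps are jointly injective. For this we construct operators on $\BD$ which add one summand to a sheaf. Their Chern degree is bounded using modifications along an anticanonical curve. That device is due to Zhao, who applied it to the diagonal of one moduli space; we need it for sheaves of different classes, and give a full proof. Section \ref{sec:hall} treats the Hall product and intersection cohomology. The resulting algebra resembles that of a symmetric quiver \cite{Efi}.

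\section{Preliminaries}\label{sec:prelim}

Here we state the results that we use, and extend them to arbitrary effective classes.

\subsection{Moduli stacks and BPS integrality}\label{subsec:stacks}
Tensoring with a line bundle $L$ replaces $A$ by $A+L$, and for ample $A$ our condition is Simpson semistability. Hence projective good moduli spaces exist, on any smooth projective surface. As $-K_S$ is ample, $\Ext^2$ vanishes between $A$-semistable sheaves on $S$. So they form a category of homological dimension one with symmetric Euler form $-\gamma\cdot\gamma'$, and $\dim\FM_\beta=\beta^2$. Write $p(V)=\sum\dim V^j(-t)^j$.

\begin{thm}[{\cite{MR,Mei,DM,Kin,BDIKP}}]\label{thm:int}
The complex $R\pi_*\BQ_{\FM_\beta}$ is a direct sum of shifted perverse sheaves. It lies in perverse degrees $\ge\beta^2+1$, and its perverse cohomology in degree $\beta^2+1$ is $\IC_\beta$. Moreover,
\begin{equation}\label{eq:int}
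1+\sum_{\beta\in\Lambda}(-t)^{-\beta^2}p(\CH_\beta)e^\beta=\PE\Big(\sum_{\beta\in\Lambda}(-t)^{-\beta^2}\frac{p(\IH_\beta)}{1-t^2}e^\beta\Big).
\end{equation}
\end{thm}

Fix $\beta$ and let $A'$ be sufficiently close to $A$. The slope $\nu(\gamma)=(A-A')\cdot\gamma/w(\gamma)$ defines Harder--Narasimhan filtrations of $A$-semistable sheaves. The factors of class $\gamma$ are the $A_\gamma$-semistable sheaves, where $A_\gamma=A'-\nu(\gamma)K_S$. The stratum of $\FM^A_\beta$ of type $(\gamma_1,\dots,\gamma_s)$ has codimension $\sum_{i<j}\gamma_i\cdot\gamma_j$ and the cohomology of $\prod\FM_{\gamma_i}^{A_{\gamma_i}}$. The stratification is perfect by the criterion of \cite{AB}. So the left side of \eqref{eq:int} factors according to slopes, up to the class $\beta$. It follows that $p(\IH_\beta)$ is unchanged by small perturbations of $A$ that fix $A\cdot\beta$.

\subsection{The descendent algebra}\label{subsec:desc}
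The symbols $\ch_k(\xi)$ generating $\BD$ are linear in $\xi$, and we set $\ch_0(\xi)=0$ and $\ch_1(1)=0$. Symbols of cohomological degree zero are kept as variables, so $\BD$ does not depend on $\beta$ or $\chi$. If $f\in\BD$ has degree $\le k$, its \emph{symbol} on a family of sheaves is its class in $\gr_k$. Unless we say otherwise, degree means Chern degree.

We write $\RHom$ for the relative derived Hom of two families. By Riemann--Roch, $c_j(-\RHom(\CF_1,\CF_2))$ is given by a universal element of $\BD\otimes\BD$ of degree $\le j$. Its part of degree $j$ does not involve the Todd class, so it changes by $(-1)^j$ when the two families are exchanged.

The action of $B\BG_m$ on a stack of sheaves induces $\exp(z\partial)$ on cohomology, where $\partial$ is a derivation with $\partial\ch_k(\xi)=\ch_{k-1}(\xi)$. Since $\partial u=1$, the cohomology is $(\ker\partial)[u]$. Setting $u=0$ is the ring homomorphism
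\[
x\longmapsto x^\circ=\sum_j(-u)^j\partial^jx/j!,
\]
which preserves $C_\bullet$. Hence $C_k=\bigoplus_ju^j(C_{k-j}\cap\ker\partial)$. For a stack $Y\times B\BG_m$ we have $\ker\partial=H^*(Y)$, and the induced filtration is the usual one defined by normalized classes. It is the same for every choice of $u\in C_1H^2$ with $\partial u=1$. We write $\int_Yx$ for $\int_Yx^\circ$.

\subsection{Sheaves on a blow-up}
Let $\sigma\colon\tS\to S$ be the blow-up of a point $p$, with exceptional curve $Z$. Let $\tA=\sigma^*A-cZ$ with $0<c<1$, so that $\tA\cdot Z=c$. Put $\delta=\chi-A\cdot c_1$ on $S$ and $\delta=\chi-\tA\cdot c_1$ on $\tS$. Following \cite{NY}, consider the class $\mathcal P$ of pure one-dimensional sheaves $\tF$ with
\[
\Hom(\CO_Z,\tF)=\Hom(\tF,\CO_Z(-1))=0.
\]

\begin{lem}\label{lem:blowup}
For $\tF\in\mathcal P$, put $m=c_1(\tF)\cdot Z$, $F=R\sigma_*\tF$ and $F^+=R\sigma_*\tF(Z)$. Then $m\ge0$, the complexes $F$ and $F^+$ are pure sheaves, and there are exact sequences
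\begin{equation}\label{eq:blowup}
0\to\CO_Z(-1)^m\to\sigma^*F\to\tF\to0,\qquad 0\to\tF\to\sigma^*F^+\to\CO_Z^m\to0 .
\end{equation}
This identifies $\mathcal P$ with the inclusions $F\subset F^+$ of pure sheaves with quotient $\CO_p^m$, also in families. Every $\tA$-semistable sheaf lies in $\mathcal P$. The (semi)stability of a sheaf in $\mathcal P$ can be tested on its subsheaves in $\mathcal P$, and on $\mathcal P$ we have
\begin{equation}\label{eq:delta}
\delta(\tF)=(1-c)\,\delta(F)+c\,\delta(F^+).
\end{equation}
\end{lem}

\begin{proof}
By Serre duality, $\RHom(\tF,\CO_Z(-1))$ and $\RHom(\CO_Z,\tF)$ are both $\BC^m[-1]$. The two semiorthogonal decompositions of the blow-up then give \eqref{eq:blowup}, with derived pullbacks. These pullbacks are thus pure sheaves, so $F$ and $F^+$ have Tor-amplitude $[-1,0]$ and are pure sheaves too. Pushing forward the second sequence gives $F^+/F=\CO_p^m$. Conversely, given $F\subset F^+$, the kernel of $\sigma^*F^+\to\CO_Z^m$ lies in $\mathcal P$, because
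\[
\RHom(\CO_Z,\sigma^*F^+)=\RHom(\sigma^*F^+,\CO_Z(-1))=0,\qquad\Ext^1(\CO_Z,\CO_Z(-1))=0.
\]
The two constructions are inverse and commute with base change. The claims on stability follow from $\delta(\CO_Z)>0>\delta(\CO_Z(-j))$ for $j\ge1$: passing to the kernel of a nonzero map to $\CO_Z(-1)$ increases $\delta$. Finally, $\delta(\tF)=\delta(F)+cm$ by \eqref{eq:blowup}.
\end{proof}

In particular, for $m=0$ pullback identifies $A$-(semi)stable with $\tA$-(semi)stable sheaves.

\subsection{Euler characteristic one}
A pure sheaf with $\chi=1$ is stable, for any polarization, if and only if all its proper subsheaves have $\chi\le0$. Its nonzero quotients then have $\chi\ge1$. So \emph{a nonzero map between two such sheaves is surjective}. The space $X_\beta$ is smooth and projective, and it is empty or of dimension $\beta^2+1$. We have $\FX_\beta=X_\beta\times B\BG_m$ and $\gr\,H^*(\FX_\beta)=G_\beta[u]$.

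\begin{thm}\label{thm:inputs}
Let $\beta$ be ample.
\begin{enumerate}
\item[(i)] \textup{(\cite[Theorem 1.2]{Zhao})} We have $P_\bullet H^*(X_\beta)=C_\bullet H^*(X_\beta)$.
\item[(ii)] \textup{(\cite[Theorem 0.1]{MS}, \cite[Theorem 1.4]{Yuan})} The spaces $\IH_\beta$ and $H^*(X_\beta)$ have the same Betti numbers.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:nonample}
Theorem \ref{thm:inputs} holds for every $\beta\in\Lambda$.
\end{lem}

\begin{proof}
We use induction on the Picard rank. Suppose first that $\beta$ is $k$ times a $(-1)$-curve, or $k$ times the fibre of a $\BP^1$-bundle. Then stable sheaves exist only for $k=1$. The moduli space is a point or $\BP^1=|\beta|$, and both claims are clear.

For any other non-ample $\beta$, the cone theorem gives a $(-1)$-curve $Z$, not proportional to $\beta$, with $\beta\cdot Z\le0$. After perturbing $A$ as in Section \ref{subsec:stacks} and twisting by a line bundle, we may assume $0<A\cdot Z<1$. The class $-K_S/w(\beta)$, which defines $X_\beta$, satisfies the same inequalities, since $w(\beta)\geq 2$. Apply Lemma \ref{lem:blowup} to the contraction of $Z$. If $\beta\cdot Z<0$, both moduli spaces are empty. If $\beta\cdot Z=0$, they are moduli spaces on the contracted surface, with the same support maps and Chern filtrations.
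\end{proof}

Duality and hard Lefschetz for the perverse filtration \cite{dCM} now give two properties.
\begin{enumerate}
\item[(G1)] The integral over $X_\beta$ vanishes on $C_{2g(\beta)-1}$, and induces a perfect pairing between the parts of $G_\beta$ of degrees $k$ and $2g(\beta)-k$.
\item[(G2)] For $j\le b$, the map $\eta^{b-j}\colon\gr_iH^{i+j}(X_\beta)\to\gr_iH^{i+2b-j}(X_\beta)$ is an isomorphism.
\end{enumerate}

\section{Integrals in top Chern degree}\label{sec:top}

The stack $\FM_\beta$ has no fundamental class over which to integrate. We replace it by projective moduli spaces of sheaves with a flag, and compare these with $X_\beta$.

\subsection{Flagged sheaves}
Fix $\beta$. Choose a smooth very ample curve $D\subset S$ with $w(D)>w(\beta)$, and let $\tS$ be the blow-up at a point $p\notin D$. The curve $D$ is not contained in the support of any sheaf considered below. Hence $V(F)=H^0(F|_D)$ is an exact functor on pure sheaves, of dimension $D\cdot c_1(F)$. In families it gives a vector bundle, and $c_j(V)\in C_j$ by Riemann--Roch. Put
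\[
n=D\cdot\beta,\qquad\tau(\beta)=2g(\beta)+\tbinom n2 .
\]

Let $m\in\{0,1\}$. A \emph{flagged sheaf} of type $(\beta,\chi,m)$ is a pure sheaf $\tF$ on $\tS$, of class $\sigma^*\beta-mZ$ and Euler characteristic $\chi$, with a full flag $V_\bullet$ in $V(\tF)$. A \emph{parameter} for this type is a rational triple $(A,c,\theta)$ with
\[
0<c<1,\qquad\theta_1>\dots>\theta_n,\qquad\textstyle\sum|\theta_j|<\epsilon,\qquad\chi-A\cdot\beta+cm+\sum\theta_j=0 .
\]
The parameters of a fixed type form a convex set. For $\tF'\subset\tF$, let $J$ be the set of jumps of $V_\bullet\cap V(\tF')$. Semistability means that $\delta(\tF')+\sum_{j\in J}\theta_j\le0$ for all $\tF'$. Since $D$ is disjoint from $Z$, Lemma \ref{lem:blowup} still applies. So for $m=0$ we are dealing with flagged sheaves $F$ on $S$, and for $m=1$ with flagged pairs $F\subset F^+$.

We choose $\epsilon$ as follows. The hyperplanes $\{\tA\cdot\gamma=k\}$, for $k\in\BZ$ and $\gamma$ an effective summand of $\sigma^*\beta$, form a periodic rational arrangement. By compactness, for small $\epsilon$ every $\tA$ has a rational neighbour $\tA_0$ with the following property: whenever $k-\tA_0\cdot\gamma$ is nonzero, $k-\tA\cdot\gamma$ has the same sign and has absolute value greater than $\epsilon$. A semistable flagged sheaf is then $\tA_0$-semistable, and only its $\tA_0$-semistable subsheaves need to be tested. By the Hilbert--Mumford criterion, our condition is thus relative GIT stability on the flag bundle of $V$ over the $\tA_0$-semistable stack. The linearization is given by $\theta$ and by the determinant line bundle of $\tA-\tA_0$. The same $D$ and $\epsilon$ serve for all effective summands of $\beta$.

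For a generic parameter we obtain a projective fine moduli space $Y$. It carries the usual virtual class for sheaves on a surface, and it is smooth of dimension $\beta^2+1+\binom n2$ when $m=0$. Let $x_j=c_1(V_j/V_{j-1})$. For $m=1$, let $\ell$ be the first Chern class of the line bundle with fibres $F^+/F$. These classes have degree $1$ by definition, and $\partial x_j=\partial\ell=1$. We realize $\BD$ using $F$. By \eqref{eq:blowup}, each class $\ch_k(\xi)$ of $\tF$ has degree $\le k-1$ in $\BD[\ell]$.

\subsection{Wall-crossing}

\begin{prop}\label{prop:top}
Let $Y$ be of type $(\beta,\chi,m)$ with a generic parameter. Let $f$ lie in $\BD[x_1,\dots,x_n]$ if $m=0$, and in $\BD[x_1,\dots,x_n,\ell]$ if $m=1$.
\begin{enumerate}
\item[(i)] If $\deg f<\tau(\beta)$, then $\int_Yf=0$.
\item[(ii)] If $m=0$ and $\deg f\le\tau(\beta)$, then $\int_Yf$ equals the integral of $f$ over the flag bundle of $V$ on $X_\beta$.
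\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $w(\beta)$, and write $\tau=\tau(\beta)$.

\emph{Step 1: for $\deg f\le\tau$, the integral does not depend on the parameter.} Join two generic parameters by a general path. A strictly semistable object on a wall has Jordan--H\"older factors with nonempty disjoint jump sets. Three factors would impose two independent conditions on $\theta$. So there are exactly two factors $\tF_1,\tF_2$, and the wall determines their types $(\beta_i,\chi_i,m_i)$. They vary in spaces $Y_1,Y_2$ to which the induction hypothesis applies. Virtual localization on the master space \cite{Tha,GP,Moc,KL} expresses the change of the integral as a constant multiple of
\begin{equation}\label{eq:wall}
\int_{Y_1\times Y_2}\Res_z\frac{f^\circ(\tF_1\oplus\tF_2)}{e(N)},\qquad z=u_1-u_2 .
\end{equation}
Here $N$ is the sum of $-\RHom(\tF_1,\tF_2)$, of $-\RHom(\tF_2,\tF_1)$, and of $n_1n_2$ line bundles with Chern classes $\pm(x_i-x_j)$. Since $m_1m_2=0$, its rank is $r=2\beta_1\cdot\beta_2+n_1n_2$. By Section \ref{subsec:desc}, the coefficient of $z^{-r-j}$ in $1/e(N)$ has degree $\le j$. The residue therefore has degree at most
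\[
\tau-r+1=\tau(\beta_1)+\tau(\beta_2)-1,
\]
and \eqref{eq:wall} vanishes by (i) for $Y_1$ and $Y_2$. We obtain functionals in degrees $\le\tau$, denoted by $I_\chi$ for $m=0$ and by $\widetilde I_\chi$ for $m=1$.

\emph{Step 2: changing $\chi$.} Take a generic parameter of type $(\beta,\chi,0)$, and a parameter of type $(\beta,\chi,1)$ with $c$ very small and nearly the same $(A,\theta)$. By \eqref{eq:delta}, a pair $F\subset F^+$ is stable exactly when $F$ is. So the second moduli space is the projectivization of the two-term complex $\RHom(\CO_p,F)[1]$ over the first. Likewise, for $c$ close to $1$ we obtain the projectivization of $\RHom(F^+,\CO_p)$ over a space of type $(\beta,\chi+1,0)$. By \eqref{eq:blowup}, the virtual tangent bundles of these projectivizations agree in $K$-theory with those coming from $\tS$. Hence the virtual classes agree \cite{Sie}.

The projective bundle formula shows that the pushforward of $\ell^j$ is the coefficient of $z^{-j-1}$ in
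\[
\mp\exp\Big(\mp\sum_{k\ge1}(k-1)!\,\ch_k(\pt)z^{-k}\Big),
\]
with the upper sign in the first case and the lower sign in the second. Call these coefficients $s_j$ and $s_j^+$. Both equal $j!\,\ch_{j+1}(\pt)$ modulo terms of degree $<j$. For $f\in\BD[x_1,\dots,x_n]$ with $j+\deg f\le\tau$, we get
\begin{equation}\label{eq:hecke}
\widetilde I_\chi\big(\ell^jf(F)\big)=I_\chi(s_jf),\qquad\widetilde I_\chi\big(\ell^jf(F^+)\big)=I_{\chi+1}(s^+_jf).
\end{equation}
Passing from $F$ to $F^+$ only adds $\ell^{k-2}/(k-2)!$ to $\ch_k(1)$. So $f(F^+)-f(F)$ has smaller degree than $f$.

\emph{Step 3: conclusion.} For $\chi=1$, $A=-K_S/w(\beta)$ and $\theta$ very small, $Y$ is the flag bundle over $X_\beta$. Pushforward along it lowers the degree by $\binom n2$, so $I_1$ vanishes in degrees $<\tau$ by (G1). It remains to show that $I_\chi=I_1$ for all $\chi$. Indeed, (i) for $m=1$ then follows from \eqref{eq:hecke}.

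If $w(\beta)=1$, all pure sheaves of class $\beta$ are stable. Twisting by powers of $K_S$ identifies their moduli spaces with $X_\beta$, and it changes each $\ch_k(\xi)$ by terms of lower degree. The claim follows in this case.

If $w(\beta)>1$, then $\dim Y=\tau+w(\beta)-1>\tau$. The only generators whose complex cohomological degree exceeds their Chern degree are the $\ch_{j+1}(\pt)$. So it suffices to consider monomials $\ch_{j+1}(\pt)f$. Let $k\le\tau$, and suppose that all $I_\chi$ vanish in degrees $<k$. By \eqref{eq:hecke} so do all $\widetilde I_\chi$. For such a monomial of degree $k$ we then find
\[
j!\,I_\chi\big(\ch_{j+1}(\pt)f\big)=\widetilde I_\chi\big(\ell^jf(F)\big)=\widetilde I_\chi\big(\ell^jf(F^+)\big)=j!\,I_{\chi+1}\big(\ch_{j+1}(\pt)f\big).
\]
Thus $I_\chi=I_1$ in degree $k$, and induction on $k$ finishes the proof.
\end{proof}

\subsection{The symbol maps}
We return to our fixed $A$. Choose a very small $\theta$ with
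\begin{equation}\label{eq:theta}
\textstyle\sum\theta_j=0,\qquad\theta_1>0>\theta_2>\dots>\theta_n,
\end{equation}
and let $Y_\beta$ be the resulting space of type $(\beta,A\cdot\beta,0)$. It parametrizes flagged $A$-semistable sheaves such that $V_1\not\subset V(F')$ for every proper $A$-semistable subsheaf $F'$. Put $\mathbf x=x_2^{n-2}x_3^{n-3}\cdots x_{n-1}$. Along the flag bundle, $x_1^{n-1-j}\mathbf x$ pushes forward to $\pm1$ for $j=0$ and to $0$ for $j>0$. So for $0\le j<n$ and $f\in\BD$ of degree $\le2g(\beta)+j$, Proposition \ref{prop:top} gives
\begin{equation}\label{eq:compare}
\int_{Y_\beta}x_1^{n-1-j}\,\mathbf x\,f=\begin{cases}\pm\int_{X_\beta}f&\text{if }j=0,\\0&\text{if }j>0.\end{cases}
\end{equation}

\begin{cor}\label{cor:rho}
For each decomposition $\bb$ of $\beta$, the map \eqref{eq:symbol} factors through a ring homomorphism $\rho_\bb\colon\gr\,\CH_\beta\to G_\bb$.
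\end{cor}

\begin{proof}
First let $\bb=(\beta)$, and let $f\in\BD$ of degree $\le k$ vanish on $\FM_\beta$. Then $f'\partial^jf$ vanishes on $\FM_\beta$ for all $j$ and $f'$. By \eqref{eq:compare}, $\int_{X_\beta}f'\partial^jf=0$ whenever $\deg f'\le2g(\beta)-k+j$. By (G1), the coefficient of $u^j$ in the symbol of $f$ on $\FX_\beta$ is zero for each $j$. This defines $\rho_\beta$. In general, pull back along the direct sum map $\prod\FM_{\beta_i}\to\FM_\beta$ and apply $\bigotimes\rho_{\beta_i}$.
\end{proof}

\section{The refined Poincar\'e series of the stacks}\label{sec:series}

In this section we show that the maps $\rho_\bb$ detect all of $\gr\,\CH_\beta$. We do so by constructing enough elements of $\BD$ with independent images. Only sheaves with $\chi=1$ enter the construction.

\subsection{A calculation on an elliptic curve}
Let $E$ be an elliptic curve. Let $\mathfrak B$ be the stack of pairs $(\CV,\CW)$ of vector bundles on $E$ of degree zero and of ranks $w,w'$. Modulo its odd generators, $H^*(\mathfrak B)$ is the polynomial ring \cite{AB} on
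\[
\mathsf a_k=\ch_k(\CV|_\pt)\quad(1\le k\le w),\qquad\mathsf b_k=\int_E\ch_{k+1}(\CV)\quad(1\le k<w),
\]
and on the analogous classes of $\CW$. Let $\mathcal I$ be the ideal generated by the $\mathsf b_k$ of both bundles.

Let $q_n\colon\mathfrak Q_n\to\mathfrak B$ be the relative Quot scheme of sequences $0\to\CS\to\CV\to\CQ\to0$ with $\CS$ of rank $n$ and degree zero. It is a proper morphism between smooth stacks of the same dimension. Using total Chern classes, define
\[
\mathsf B_n=q_{n*}\,c\big(\RHom(\CW,\CQ)\big),\qquad\mathsf B=\frac1w\sum_{n=0}^w(-1)^n(w-n)\,\mathsf B_n .
\]
After any base change, $\mathsf B_n$ is computed by the virtual class of the Quot scheme. For $w=w'$ the next lemma is contained in \cite[Theorem 4.5]{Zhao}. We prove it by a Vafa--Intriligator calculation in the style of \cite{MO}.

\begin{lem}\label{lem:quot}
Modulo odd generators, every homogeneous component of $\mathsf B$ lies in $\mathcal I^{w-1}$.
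\end{lem}

\begin{proof}
Take $\CV=\bigoplus L_i$, where $L_i$ has degree $d_i$ and torus weight $x_i$. Take $\CW$ to be a similar sum, with degrees $d'_j$ and weights $y_j$. Here $\sum d_i=\sum d'_j=0$. Then $\mathsf a_k=\sum x_i^k/k!$ and $\mathsf b_k=\sum d_ix_i^k/k!$. For distinct $x_i$, the $\mathsf b_k$ are linear coordinates on $\{\sum d_i=0\}$. So it suffices to show that each coefficient of $\mathsf B$ as a series in $(x,y)$ is a polynomial in $(d,d')$ vanishing to order at least $w-1$ at the origin.

The fixed components of the Quot scheme parametrize subsheaves $\CS=\bigoplus_{i\in I}\CS_i$, where $|I|=n$ and $\CS_i\subset L_i$ has degree $e_i$, with $\sum e_i=0$. They are products of the spaces $\Sym^{m_i}E$ with $m_i=d_i-e_i$. The virtual normal bundle is
\[
\sum_{i\in I,\ k\ne i}\RHom(\CS_i,L_k)-\sum_{i,k\in I,\ k\ne i}\RHom(\CS_i,\CS_k).
\]
By Serre duality the second sum has Euler class $\prod_{i<k}(-1)^{e_i-e_k}=1$. So the contribution of a fixed component is $c(\RHom(\CW,\CV))$ times a product of one integral for each $i\in I$.

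Let $\kappa$ and $\vartheta$ be the point and theta classes on $\Sym^{m}E$. We have $\vartheta^2=0$ and $\int\kappa^m=\int\kappa^{m-1}\vartheta=1$, with $\vartheta=0$ if $m=0$. Put $z=x_i-\kappa$. By Riemann--Roch,
\begin{align*}
e\big(-\RHom(\CS_i,L_k)\big)&=(x_k-z)^{e_i-d_k}\Big(1+\frac{\vartheta}{x_k-z}\Big),\\
c\big(-\RHom(\CW,\CS_i)\big)&=\prod_j(1+z-y_j)^{d'_j-e_i}\Big(1+\frac{\vartheta}{1+z-y_j}\Big).
\end{align*}
Define
\[
Q(z)=\frac{\prod_k(x_k-z)}{\prod_j(1+z-y_j)},\qquad\phi(z)=\prod_k(x_k-z)^{-d_k}\prod_j(1+z-y_j)^{d'_j}.
\]
The $i$-th integral is then $\Res_{z=x_i}\phi\,Q^{e_i}\,d\log Q$. This is the coefficient of $\zeta^{-e_i}$ in $\phi(z_i(\zeta))$, where $z_i(\zeta)$ is the solution of $Q(z)=\zeta$ near $x_i$. Summing over the fixed components and over $n$, we obtain
\begin{equation}\label{eq:VI}
\mathsf B=\frac1w\,c\big(\RHom(\CW,\CV)\big)\cdot[\zeta^0]\sum_{i=1}^w\prod_{k\ne i}\big(1-\phi(z_k(\zeta))\big).
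\end{equation}

Fix a small $r>0$, and regard $x,y$ as complex numbers much smaller than $r$. For $|\zeta|\le r$, the $z_k(\zeta)$ are all the solutions of $Q(z)=\zeta$ in $|z|<1/2$. The sum in \eqref{eq:VI} is symmetric in them, hence holomorphic for $0<|\zeta|\le r$. Its constant term is its mean over $|\zeta|=r$. On this circle the solutions are much larger than the $x_k$, and since the degrees sum to zero,
\[
\phi(z)=\exp\Big(-\sum_kd_k\log\Big(1-\frac{x_k}z\Big)+\sum_jd'_j\log\Big(1-\frac{y_j}{1+z}\Big)\Big).
\]
Thus each of the $w-1$ factors $1-\phi(z_k)$ has Taylor coefficients in $(x,y)$ that are polynomials in $(d,d')$ without constant term. The coefficients of $c(\RHom(\CW,\CV))$ are polynomials as well, and the lemma follows.
\end{proof}

\subsection{Modified Mumford classes}
Fix nonzero effective classes $\gamma$ and $\beta$. Let $\bb$ be a decomposition of $\beta$ with
\begin{equation}\label{eq:large}
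w(\beta_i)\ge w(\gamma)\quad\text{for all }i.
\end{equation}
On $\FX_\gamma\times\prod\FX_{\beta_i}$ we have the universal sheaves $\CG$ and $\CF=\bigoplus\CF_i$. The Mumford class $c_m(-\RHom(\CG,\CF))$ has degree $\le m$. We lower this bound by a formula that does not depend on $\bb$.

\begin{prop}\label{prop:mumford}
For each $m>\gamma\cdot\beta$ there is $\Xi_m\in\BD\otimes\BD$, of degree $\le m-w(\gamma)+1$, such that $\Xi_m(\CG,\CF)=c_m(-\RHom(\CG,\CF))$ for every $\bb$ satisfying \eqref{eq:large}.
\end{prop}

\begin{proof}
We may assume $w=w(\gamma)\ge2$. Let $\iota\colon E\hookrightarrow S$ be a smooth anticanonical curve, and let $\Phi$ be the Fourier--Mukai transform from $E$ to $\Pic^0E\simeq E$.

Let $F$ be stable with $\chi=1$ and $w(F)\ge2$, and let $L\in\Pic^0E$. Then $\Hom(F,\iota_*L)=0$ by stability. A nonzero map $\iota_*L(E)\to F$ would be injective, with $\chi(L(E))=K_S^2\ge1$. It would then be an isomorphism, forcing $w(F)=K_S^2=1$. So there is no such map. These two vanishings say that $R\Gamma(L\iota^*F\otimes L^{-1})$ has no cohomology in degrees $1$ and $-1$. Therefore $\CV_F=\Phi(L\iota^*F)$ is a vector bundle, of rank $w(F)$ and degree zero. In families its odd classes vanish, and
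\[
\mathsf a_k=\ch_{k+1}(-K_S),\qquad\mathsf b_k=-\ch_k(\pt).
\]
These have degrees $k$ and $k-1$. Substitute these expressions for $(\CV,\CW)=(\CV_\CG,\CV_\CF)$ in $\mathsf B$. Define $\Xi_m$ as the part of cohomological degree $2m$ of
\[
(-1)^m\,c\big(-\RHom(\CF,\CG)\big)\cdot\mathsf B .
\]
Lemma \ref{lem:quot} gives the bound on its degree.

To evaluate $\Xi_m$, take a point $0\to\CS\to\CV_G\to\CQ\to0$ of $\mathfrak Q_n$. Define a complex $K$ by the first of the triangles
\[
K\to G\to\iota_*\Phi^{-1}\CQ,\qquad G(-E)\to K\to\iota_*\Phi^{-1}\CS ;
\]
the second follows from the octahedral axiom. By adjunction, in $K$-theory we have
\[
-\RHom(F,K)=-\RHom(F,G)+\RHom(\CV_F,\CQ).
\]
So the term of $\Xi_m$ involving $\mathsf B_n$ is a multiple of the pushforward of $c_m(-\RHom(F,K))$.

The groups $\Ext^j(F_i,K)$ vanish unless $0\le j\le2$. The two triangles, Serre duality and the adjunctions for $\iota$ give
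\begin{align*}
\Hom(F_i,K)&=\ker\big(\Hom(F_i,G)\to\Hom(\CV_{F_i},\CQ)\big),\\
\Ext^2(F_i,K)^\vee&=\ker\big(\Hom(G,F_i)\to\Hom(\CS,\CV_{F_i})\big).
\end{align*}
We claim that both are zero when $0<n<w$.

A nonzero map $F_i\to G$ is surjective, and its kernel $F_0$ is zero or semistable with $\chi=0$. So $\Hom(F_0,\iota_*L)=0$ for general $L$, which means that $\CV_{F_i}\to\CV_G$ is generically surjective. As $\CQ$ has positive rank, the composite to $\CQ$ is nonzero. A nonzero map $G\to F_i$ is surjective, hence an isomorphism by \eqref{eq:large}. As $\CS\ne0$, the induced map $\CS\to\CV_{F_i}$ is nonzero. This proves the claim.

For $0<n<w$ the complex $\RHom(F,K)[1]$ is thus a vector bundle of rank $\gamma\cdot\beta<m$, and it contributes nothing. The term $n=w$ has coefficient zero. For $n=0$ we have $K=G(-E)$, and Serre duality gives $(-1)^mc_m(-\RHom(F,K))=c_m(-\RHom(G,F))$.
\end{proof}

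\subsection{Adding a summand}
Write $H^*(\FX_\gamma)=H^*(X_\gamma)[u]$, and let $\CG^\circ$ be the formal twist of $\CG$ with Chern character $e^{-u}\ch(\CG)$. For $v,f\in\BD$ define
\begin{equation}\label{eq:star}
v\star f=-[u^{-1}]\int_{X_\gamma}v(\CG)\,f(\CF-\CG)\sum_{m>\gamma\cdot\beta}(-u)^{\gamma\cdot\beta-m}\,\Xi_m(\CG^\circ,\CF)\ \in\BD .
\end{equation}
In this formula the integral is taken coefficientwise in $u$. The descendents of $\CF$ are left as variables, and $f(\CF-\CG)$ is defined by additivity of the Chern character.

By Proposition \ref{prop:mumford}, the coefficient of $u^{-1}$ in the integrand has degree at most $\deg v+\deg f+\gamma\cdot\beta-w(\gamma)+2$. By (G1), integration lowers the degree by at least $\gamma^2-w(\gamma)+2$. Hence
\begin{equation}\label{eq:stardeg}
\deg(v\star f)\le\deg v+\deg f+\gamma\cdot(\beta-\gamma).
\end{equation}
The cohomological degree is shifted by $2\gamma\cdot(\beta-\gamma)$. We always take the symbol of $v\star f$ in the degree on the right of \eqref{eq:stardeg}.

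Invert the nonzerodivisors $u_i-u_k$ in $G_\bb$. Let $\se_{ik}$ be the symbol of the Euler class of $-\RHom(\CF_i,\CF_k)$. It is a unit, of the form $(u_k-u_i)^{\beta_i\cdot\beta_k}(1+\text{nilpotent})$. By Section \ref{subsec:desc},
\begin{equation}\label{eq:sign}
\se_{ki}=(-1)^{\beta_i\cdot\beta_k}\se_{ik}.
\end{equation}

\begin{lem}\label{lem:star}
If $\bb$ satisfies \eqref{eq:large}, the symbol of $v\star f$ in $G_\bb$ is
\[
\sum_{i\,:\,\beta_i=\gamma}v(\CF_i)\,f\Big(\bigoplus_{k\ne i}\CF_k\Big)\prod_{k\ne i}\se_{ik}.
\]
\end{lem}

\begin{proof}
Replace $\Xi_m$ by the Mumford class, using Proposition \ref{prop:mumford}. Adding the terms with $m\le\gamma\cdot\beta$ does not change the coefficient of $u^{-1}$. The sum in \eqref{eq:star} then becomes $\prod_ie(-\RHom(\CG,\CF_i))$, and the $i$-th factor is a Laurent polynomial in $u_i-u$.

We have $\Ext^2(G,F_i)=0$, because all subsheaves of $G\otimes K_S$ have $\chi\le0$. If $\beta_i\ne\gamma$, then also $\Hom(G,F_i)=0$ by \eqref{eq:large}, so the $i$-th factor is a polynomial. If $\beta_i=\gamma$, then $\Hom$ is supported on the diagonal $\Delta$. By the Porteous formula, as in \cite{Bea}, the polar part is $[\Delta]/(u_i-u)$; higher poles are absent because the two normalizations agree on $\Delta$. Now sum the residues at $u=u_i$ and take symbols.
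\end{proof}

\subsection{Concluding the count}
Choose a total order on $\Lambda$ refining $w$. For each $\gamma\in\Lambda$ choose a bihomogeneous basis of $G_\gamma[u]$, whose elements we call \emph{letters}. Order all letters totally, comparing their classes first. A \emph{word} of class $\beta$ is a sequence of letters $v_1\le\dots\le v_s$ whose classes $\bg=(\gamma_1,\dots,\gamma_s)$ sum to $\beta$, and in which no letter with $\gamma_i^2$ odd is repeated. We call $\bg$ its type. Its Chern and cohomological degrees are the sums of those of its letters, increased by $N$ and $2N$ respectively, where $N=\sum_{i<k}\gamma_i\cdot\gamma_k$. To a word we attach the element
\begin{equation}\label{eq:symm}
\prod_{i<k}\se_{ik}\cdot\sum_{\varpi}\pm\,v_1(\CF_{\varpi(1)})\cdots v_s(\CF_{\varpi(s)})
\end{equation}
of the localization of $G_\bg$. Here $\varpi$ runs over the permutations preserving $\bg$, and each inversion $(i,k)$ contributes the sign $(-1)^{\gamma_i\cdot\gamma_k}$. For the words of a fixed type these elements are linearly independent: up to a unit, they form the standard basis of a product of symmetric and exterior powers.

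\begin{prop}\label{prop:detect}
The ring $\CH_\beta$ is tautologically generated, and the maps $\rho_\bb$ are jointly injective on $\gr\,\CH_\beta$. In each bidegree, $\dim\gr\,\CH_\beta$ is the number of words of class $\beta$.
\end{prop}

\begin{proof}
Lift the letters to bihomogeneous elements of $\BD$. To a word of type $\bg$, associate $v_1\star(v_2\star(\cdots\star v_s))$. By \eqref{eq:stardeg}, it defines an element of $\gr\,\CH_\beta$ in the bidegree of the word. Let $\bb$ be a nondecreasing decomposition. Repeated use of Lemma \ref{lem:star} shows that $\rho_\bb$ kills this element if $\bb$ is lexicographically larger than $\bg$. For $\bb=\bg$ it gives \eqref{eq:symm}, by \eqref{eq:sign}. Condition \eqref{eq:large} holds at each step, since we always remove a smallest class.

So the images of these elements under $(\rho_\bb)_\bb$ are linearly independent. By \eqref{eq:int} and Lemma \ref{lem:nonample}, the number of words of each cohomological degree equals the corresponding Betti number of $\FM_\beta$. All the claims follow.
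\end{proof}

This proves Theorem \ref{thm:structure}(i). It also proves \eqref{eq:PE} with $\Omega(X_\beta)$ in place of $\Omega^P_\beta$, since the plethystic exponential counts words.

\section{The Hall product and \texorpdfstring{$P=C$}{P=C}}\label{sec:hall}

We now use the maps $\rho_\bb$ to locate Hall products and intersection cohomology in the Chern filtration.

\subsection{The Chern degree of a Hall product}
Let $\beta=\gamma+\gamma'$ in $\Lambda$. Let $\mathfrak E$ be the smooth stack of sequences $0\to F'\to F\to F''\to0$ of $A$-semistable sheaves, with $F'$ of class $\gamma$ and $F''$ of class $\gamma'$. It is a relative Quot scheme over $\FM_\beta$, hence proper. The Hall product $\sm\colon\CH_\gamma\otimes\CH_{\gamma'}\to\CH_\beta$ is pullback to $\mathfrak E$ followed by pushforward. Put
\[
\CJ_k=\sm\big(C_{k-\gamma\cdot\gamma'}(\CH_\gamma\otimes\CH_{\gamma'})\big).
\]
The projection formula gives $C_j\cdot\CJ_k\subset\CJ_{j+k}$, and equivariance for $B\BG_m$ gives $\partial\CJ_k\subset\CJ_{k-1}$.

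For a decomposition $\bb$, restrict $\mathfrak E$ along the direct sum map $\oplus\colon\prod\FM_{\beta_i}\to\FM_\beta$. Let $(\BC^*)^s$ scale the summands, with equivariant parameters $z_i$ of degree $1$. The relative tangent complex is $\RHom(F',F)-\RHom(F',F')=\RHom(F',F'')$, so localization gives the standard identity (cf.\ \cite{Dav})
\begin{equation}\label{eq:green}
\oplus^*\sm(y)=\sum\sm^{\otimes s}\Big(\oplus^*y\cdot\prod_{i\ne k}e\big(-\RHom(\CF'_i,\CF''_k)\big)\Big).
\end{equation}
The sum runs over the splittings $\beta_i=\gamma_i+\gamma_i'$ in $\Lambda\cup\{0\}$ with $\sum\gamma_i=\gamma$. The Euler classes are expanded in powers of $(z_k-z_i)^{-1}$.

\begin{prop}\label{prop:hall}
We have $\CJ_k\subset C_k\CH_\beta$, and $\rho_\beta$ kills the image of $\CJ_k$ in $\gr_k\CH_\beta$.
\end{prop}

\begin{proof}
We use induction on $w(\beta)$, and write $g=g(\beta)$. For $s\ge2$, the induction hypothesis and \eqref{eq:green} give $\oplus^*\CJ_k\subset C_k$, because $\sum_{i,k}\gamma_i\cdot\gamma_k'=\gamma\cdot\gamma'$. Proposition \ref{prop:detect} therefore implies:
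\begin{enumerate}
\item[(a)] If $x\in\CJ_k$ has nonzero class in $\gr_l$ with $l>k$, then $\rho_\beta$ does not kill this class.
\end{enumerate}
Replacing $x$ by a suitable $f\partial^jx$ and using (G1), we also have:
\begin{enumerate}
\item[(b)] If $\rho_\beta$ does not kill the class of $x\in\CJ_k\cap C_l$ in $\gr_l$, then there is $x'\in\CJ_{2g-(l-k)}\cap C_{2g}$ with $\int_{X_\beta}\rho_\beta(x')\ne0$.
\end{enumerate}
Since $\CJ_k=0$ for $k<\gamma\cdot\gamma'$, these two facts bound the excess $l-k$ in (a). So there is a least $\varepsilon\ge0$ such that $\CJ_k\subset C_{k+\varepsilon}$ for all $k$.

Let $x'=\sm(y)$ with $y\in C_{2g-\varepsilon-\gamma\cdot\gamma'}$. Pull $\mathfrak E$ back to the stack of flagged sheaves defined by \eqref{eq:theta}. There the map $V_1\to V(F'')$ vanishes nowhere, so the Euler class of $\Hom(V_1,V(F''))$ is zero. Put $n''=D\cdot\gamma'$, which is less than $n$. Multiplying by $y$ and pushing forward, we obtain the relation
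\[
\sum_{j=0}^{n''}(-x_1)^{n''-j}\,\sm\big(y\cdot c_j(V(F''))\big)=0 .
\]
The $j$-th Hall product lies in $\CJ_{2g-\varepsilon+j}\subset C_{2g+j}$. Multiply the relation by $x_1^{n-n''-1}\mathbf x$ and integrate over $Y_\beta$. By \eqref{eq:compare} only $j=0$ contributes, and so $\int_{X_\beta}\rho_\beta(x')=0$.

By (b), $\rho_\beta$ kills the image of $\CJ_k$ in $\gr_{k+\varepsilon}$ for every $k$. If $\varepsilon>0$, then (a) gives $\CJ_k\subset C_{k+\varepsilon-1}$ for every $k$, contrary to minimality. Hence $\varepsilon=0$, and both claims follow.
\end{proof}

The Hall product thus descends to $\gr\,\CH$. Apply $\bigotimes\rho_{\beta_i}$ to \eqref{eq:green}. By Proposition \ref{prop:hall}, every term in which some $\beta_i$ is split nontrivially vanishes. For $x\in\gr\,\CH_\gamma$ and $x'\in\gr\,\CH_{\gamma'}$ we are left with
\begin{equation}\label{eq:shuffle}
\rho_\bb(x*x')=\sum_{I}\rho_{(\beta_i)_{i\in I}}(x)\,\rho_{(\beta_k)_{k\notin I}}(x')\prod_{i\in I,\ k\notin I}\se_{ik},
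\end{equation}
where $I$ runs over the subsets with $\sum_{i\in I}\beta_i=\gamma$.

\begin{cor}\label{cor:pbw}
In $\gr\,\CH$ we have $x*x'=(-1)^{\gamma\cdot\gamma'}x'*x$. Choose for each letter $v$ of class $\gamma$ any bihomogeneous $\hat v\in\gr\,\CH_\gamma$ with $\rho_\gamma(\hat v)=v$. Then the products $\hat v_1*\dots*\hat v_s$ over all words of class $\beta$ form a basis of $\gr\,\CH_\beta$. Those with $s\ge2$ form a basis of $\ker\rho_\beta$.
\end{cor}

\begin{proof}
The first claim follows from \eqref{eq:shuffle}, \eqref{eq:sign} and Proposition \ref{prop:detect}. Consider the product attached to a word of type $\bg$ and length $s$, and let $\bb$ be a nondecreasing decomposition with at most $s$ parts. By \eqref{eq:shuffle}, $\rho_\bb$ sends this product to \eqref{eq:symm} if $\bb=\bg$, and to zero otherwise. So the products are independent, and they form a basis by Proposition \ref{prop:detect}. The case $\bb=(\beta)$ gives the last claim.
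\end{proof}

\subsection{Intersection cohomology}
Give $\IH_\beta\subset\CH_\beta$ the induced Chern filtration. On a product of two stacks, let $\partial_1$ denote $\partial$ acting on the first factor.

\begin{lem}\label{lem:bound}
Let $x\in\IH_\beta$. Then $\partial x=0$. For a decomposition $(\beta_1,\beta_2)$, we have $\partial_1^j(\oplus^*x)=0$ for all $j\ge\max(0,\beta_1\cdot\beta_2)$.
\end{lem}

\begin{proof}
The action of $B\BG_m$ is over the good moduli space, so $\partial$ comes from a morphism $R\pi_*\BQ\to R\pi_*\BQ[-2]$. Its restriction to $\IC_\beta[-\beta^2-1]$ vanishes, as the target lies in perverse degrees $\ge\beta^2+3$.

The direct sum map $\alpha\colon M_{\beta_1}\times M_{\beta_2}\to M_\beta$ is finite, and its image misses the stable locus. Hence $\alpha^*\IC_\beta[-\beta^2-1]$ lies in perverse degrees $\le\beta^2$. The map $x\mapsto\partial_1^j(\oplus^*x)$ is induced by a morphism
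\[
\alpha^*\IC_\beta[-\beta^2-1]\longrightarrow\big(R\pi_*\BQ_{\FM_{\beta_1}}\boxtimes R\pi_*\BQ_{\FM_{\beta_2}}\big)[-2j].
\]
By Theorem \ref{thm:int}, the target lies in perverse degrees $\ge\beta_1^2+\beta_2^2+2+2j>\beta^2$. So the morphism is zero.
\end{proof}

\begin{prop}\label{prop:IH}
The map $\rho_\beta$ restricts to an isomorphism $\gr\,\IH_\beta\simeq G_\beta$, and $C_\bullet\IH_\beta=P_\bullet\IH_\beta$.
\end{prop}

\begin{proof}
Since $\partial$ kills $\IH_\beta$, the image of $\gr\,\IH_\beta$ lies in $G_\beta$. Suppose that $0\ne x\in\gr\,\IH_\beta$ is killed by $\rho_\beta$. Expand $x$ in the basis of Corollary \ref{cor:pbw}, and let $\bg$ be the type of a shortest word that occurs. It has at least two parts. By the proof of that corollary,
\[
\rho_\bg(x)=\varphi\cdot\prod_{i<k}\se_{ik}\qquad\text{with }0\ne\varphi\in G_\bg .
\]
As a series in $u_1^{-1}$, the product of the $\se_{ik}$ starts with a unit times $u_1^{\gamma_1\cdot(\beta-\gamma_1)}$. So $\rho_\bg(x)$ is nonzero and has degree at least $\gamma_1\cdot(\beta-\gamma_1)$ in $u_1$. This contradicts Lemma \ref{lem:bound} for the decomposition $(\gamma_1,\beta-\gamma_1)$. Thus $\gr\,\IH_\beta\to G_\beta$ is injective, and it is bijective by Lemma \ref{lem:nonample}.

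Multiplication by $\eta$ preserves $\IH_\beta$ and commutes with $\rho_\beta$. So (G2) holds for $\gr\,\IH_\beta$. This says that $j\mapsto\bigoplus_mC_{m-j}\IH^m_\beta$ is the weight filtration of the nilpotent operator $\eta$, centered at $b$. The same holds with $P$ in place of $C$, by the decomposition theorem and hard Lefschetz for the perverse cohomology sheaves \cite{dCM}. The weight filtration is unique, so $C=P$ on $\IH_\beta$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:formula} and \ref{thm:structure}]
Proposition \ref{prop:IH} gives Theorem \ref{thm:structure}(iii) and the second equality of Theorem \ref{thm:main}. It also gives $\Omega^P_\beta=\Omega(X_\beta)$, which completes the proof of Theorem \ref{thm:formula}. In Corollary \ref{cor:pbw} we may now take all the lifts $\hat v$ in $(\gr\,\IH_\gamma)[u]$. Together with Proposition \ref{prop:hall}, this proves Theorem \ref{thm:structure}(ii). Propositions \ref{prop:hall} and \ref{prop:IH} give $P_k\CH_\beta\subset C_k\CH_\beta$. The basis just chosen shows that $P_k\CH_\beta$ surjects onto $\gr_k\CH_\beta$ for every $k$. Hence the two filtrations are equal.
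\end{proof}

\subsection{Intermediate stacks}
We end with a counterpart of the formula of \cite{LMP} for Harder--Narasimhan truncations. Let $A'$ be close to $A$, and use the notation of Section \ref{subsec:stacks}. The polygon of a type $\bg$ has edges $\big(w(\gamma_i),(A-A')\cdot\gamma_i\big)$.

\begin{cor}\label{cor:intermediate}
Let $\mathfrak U\subset\FM^A_\beta$ be the open union of the strata whose polygon lies on or below a given one. Summing over the types $\bg$ of these strata, we have
\[
\Omega(\mathfrak U)=\sum_\bg(qt)^{\sum_{i<k}\gamma_i\cdot\gamma_k}\prod_i\Omega\big(\FM_{\gamma_i}^{A_{\gamma_i}}\big).
\]
\end{cor}

\begin{proof}
For $\mathfrak U=\FM_\beta^A$ this follows from \eqref{eq:PE}, since $\Omega^P_\gamma$ does not depend on the stability condition. In general, choose bases of the $H^*(\FM_{\gamma}^{A_{\gamma}})$ adapted to $C_\bullet$, and lift them to $\CH_\gamma$ without raising the degree. For each type $\bg$, form the Hall products of these lifts. They restrict to the Gysin images from the stratum of type $\bg$, and are otherwise supported on strata with higher polygons. As the stratification is perfect, they form a basis of $\CH_\beta$.

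Proposition \ref{prop:hall} bounds their degrees, and the formula for $\FM_\beta^A$ shows that with these bounds the basis is adapted to $C_\bullet$. The elements whose type does not occur in $\mathfrak U$ vanish on $\mathfrak U$. The others restrict to a basis of $H^*(\mathfrak U)$. This basis is adapted too, because $C_kH^*(\mathfrak U)$ is the image of $C_k\CH_\beta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983).

\bibitem{Bea} A. Beauville, \emph{Sur la cohomologie de certains espaces de modules de fibr\'es vectoriels}, in Geometry and analysis (Bombay, 1992), Tata Inst. Fund. Res., 1995.

\bibitem{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo and T. P\u adurariu, \emph{Cohomology of symmetric stacks}, arXiv:2502.04253.

\bibitem{dCM} M. de Cataldo and L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

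\bibitem{Dav} B. Davison, \emph{The critical CoHA of a quiver with potential}, Q. J. Math. 68 (2017).

\bibitem{DHKSV} B. Davison, L. Hennecart, T. Kinjo, O. Schiffmann and E. Vasserot, \emph{Hecke operators on symplectic surfaces and $\chi$-independence}, arXiv:2607.01355.

\bibitem{DM} B. Davison and S. Meinhardt, \emph{Cohomological Donaldson--Thomas theory of a quiver with potential and quantum enveloping algebras}, Invent. Math. 221 (2020).

\bibitem{Efi} A. Efimov, \emph{Cohomological Hall algebra of a symmetric quiver}, Compos. Math. 148 (2012).

\bibitem{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem{Joy} D. Joyce, \emph{Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694.

\bibitem{KL} Y.-H. Kiem and J. Li, \emph{A wall crossing formula of Donaldson--Thomas invariants without Chern--Simons functionals}, Asian J. Math. 17 (2013).

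\bibitem{Kin} T. Kinjo, \emph{Decomposition theorem for good moduli morphisms}, arXiv:2407.06160.

\bibitem{KLMP} Y. Kononov, W. Lim, M. Moreira and W. Pi, \emph{Cohomology rings of the moduli of one-dimensional sheaves on the projective plane}, arXiv:2403.06277.

\bibitem{KPS} Y. Kononov, W. Pi and J. Shen, \emph{Perverse filtrations, Chern filtrations, and refined BPS invariants for local $\BP^2$}, Adv. Math. 433 (2023).

\bibitem{LMP} W. Lim, M. Moreira and W. Pi, \emph{On the Chern filtration for the moduli of bundles on curves}, arXiv preprint, 2024.

\bibitem{MO} A. Marian and D. Oprea, \emph{Virtual intersections on the Quot scheme and Vafa--Intriligator formulas}, Duke Math. J. 136 (2007).

\bibitem{MS} D. Maulik and J. Shen, \emph{Cohomological $\chi$-independence for moduli of one-dimensional sheaves and moduli of Higgs bundles}, Geom. Topol. 27 (2023).

\bibitem{MSY} D. Maulik, J. Shen and Q. Yin, \emph{Perverse filtrations and Fourier transforms}, Acta Math. 234 (2025).

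\bibitem{Mei} S. Meinhardt, \emph{Donaldson--Thomas invariants vs.\ intersection complexes for categories of homological dimension one}, arXiv:1512.03343.

\bibitem{Moc} T. Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009.

\bibitem{MR} S. Mozgovoy and M. Reineke, \emph{Intersection cohomology of moduli spaces of vector bundles over curves}, arXiv:1512.04076.

\bibitem{NY} H. Nakajima and K. Yoshioka, \emph{Perverse coherent sheaves on blow-up. II. Wall-crossing and Betti numbers formula}, J. Algebraic Geom. 20 (2011).

\bibitem{PSSZ} W. Pi, J. Shen, F. Si and F. Zhang, \emph{Cohomological stabilization, perverse filtrations, and refined BPS invariants for del Pezzo surfaces}, arXiv preprint, 2024.

\bibitem{Sie} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Vieweg, 2004.

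\bibitem{Tha} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).

\bibitem{Yuan} Y. Yuan, \emph{Sheaves on non-reduced curves in a projective surface}, Sci. China Math. 66 (2023).

\bibitem{Zhao} L. Zhao, \emph{The $P=C$ conjecture for del Pezzo surfaces}, arXiv:2612.43144.

\end{thebibliography}

\end{document}
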